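\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Definition}[theorem]{Definition}

\def\curl{\operatorname{curl}}
\def\div{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\,{\rm d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[A small light body with vanishing circulation]{Dynamics of a small light body with vanishing circulation in a two dimensional perfect fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a rigid body of size $\eps$ and of fixed density which moves freely in a planar Euler flow. When the circulation around the body is fixed and nonzero, the body is known to become a point vortex as $\eps\to0$. We treat the case where the circulation is zero or of order $\eps^2$, for any smooth shape, any initial velocity and any smooth compactly supported vorticity. The limit particle does not follow the fluid. It obeys an averaged system which depends on its shape and which preserves the action of its fast angular oscillations away from a separatrix. For homogeneous discs, and for well-prepared bodies of any shape, this justifies the added mass and lift law of Taylor and of Auton, Hunt and Prud'homme. In general the lift contains a memory term, due to fluid trapped around the body. We prove that this term vanishes for all data if and only if the body is a disc whose center is its center of mass.
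\end{abstract}

\maketitle

\section{Introduction}

We study a small rigid body which moves freely in an incompressible perfect fluid of density $1$ filling the rest of the plane. Its shape is the closure $\cS$ of a bounded simply connected domain with $C^\infty$ boundary. Its mass distribution is a measure ${\rm d}m$ on $\cS$ with a bounded positive density. We write $m$ for the total mass, $\mathcal J$ for the moment of inertia about the center of mass, $|\cS|$ for the area, and $\cF:=\R^2\setminus\cS$. For $\eps\in(0,1)$ the body and the fluid occupy at time $t$ the sets
\[
\cS^\eps(t):=h^\eps(t)+\eps R(\theta^\eps(t))\cS,\qquad \cF^\eps(t):=\R^2\setminus\cS^\eps(t),
\]
where $R(\theta)$ is the rotation of angle $\theta\in\T:=\R/2\pi\mathbb Z$. The density of the body does not depend on $\eps$. If $x_g^\eps(t)$ denotes its center of mass, the equations of motion read:
\begin{subequations}\label{SYS}
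\begin{alignat}{2}
\nonumber\textbf{Fluid equations:}\\
\partial_tu^\eps+(u^\eps\cdot\nabla)u^\eps+\nabla\pi^\eps&=0,\qquad\div u^\eps=0&\quad&\text{in }\cF^\eps(t),\\
\nonumber\textbf{Solid equations:}\\
\eps^2m\,(x_g^\eps)''&=\int_{\partial\cS^\eps(t)}\pi^\eps n\dd l,\label{Newton1}\\
\eps^4\mathcal J(\theta^\eps)''&=\int_{\partial\cS^\eps(t)}\pi^\eps(x-x_g^\eps)^\perp\cdot n\dd l,\label{Newton2}\\
\nonumber\textbf{Boundary conditions:}\\
u^\eps\cdot n&=\big((h^\eps)'+(\theta^\eps)'(x-h^\eps)^\perp\big)\cdot n&&\text{on }\partial\cS^\eps(t),\\
u^\eps&\to0&&\text{as }|x|\to\infty.
\end{alignat}
\end{subequations}
Here $x^\perp:=(-x_2,x_1)$, ${\rm d}l$ is the arc length, $\tau$ is the counterclockwise unit tangent, and $n=\tau^\perp$ points into the body. We fix $\omega_0\in C_c^\infty(\R^2)$, $h_0,\ell_0\in\R^2$ and $\theta_0,r_0,\gamma\in\R$, and we prescribe
\begin{equation}\label{data}
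\begin{gathered}
\big(h^\eps,(h^\eps)',\theta^\eps\big)(0)=(h_0,\ell_0,\theta_0),\qquad \eps(\theta^\eps)'(0)\to r_0,\\
\curl u^\eps(0)=\omega_0\ \text{ in }\cF^\eps(0),\qquad\int_{\partial\cS^\eps(0)}u^\eps(0)\cdot\tau\dd l=\eps^2\gamma .
\end{gathered}
\end{equation}
A bounded initial angular velocity corresponds to $r_0=0$. The two natural values of $\gamma$ are $0$ and $|\cS|\omega_0(h_0)$; the second one gives, at leading order, the circulation of the undisturbed flow.

By \cite{GLS} (see also \cite[Theorem 1.1]{GLS2}), Problem \eqref{SYS}--\eqref{data} has a unique global solution with $(h^\eps,\theta^\eps)$ of class $C^2$ and $u^\eps$ log-Lipschitz. The circulation is conserved, and the vorticity $\omega^\eps:=\curl u^\eps$ is transported and compactly supported. Since $\omega_0$ is smooth, the usual bootstrap between the regularity of the flow and Schauder estimates shows that $u^\eps$ is $C^1$ in time and smooth in space.

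We denote by $(U,P)$ the solution of the Euler equations in $\R^2$, without any body, whose initial vorticity is $\omega_0$ and whose velocity vanishes at infinity. We set
\[
W:=\curl U,\qquad a:=\partial_tU+(U\cdot\nabla)U=-\nabla P,\qquad DU:=(\partial_jU_i)_{i,j}.
\]
On bounded time intervals $U$ and all its derivatives are bounded and $W$ has bounded support.

The limit dynamics involves the added inertia of $\cS$. For a smooth divergence-free field $X$ on $\cS$, let $\varphi_X$ be the harmonic function in $\cF$ which vanishes at infinity and satisfies $\partial_n\varphi_X=X\cdot n$ on $\partial\cS$. We use the scalar product
\begin{equation}\label{scal}
\langle X,Y\rangle:=\int_\cS X\cdot Y\dd m+\int_\cF\nabla\varphi_X\cdot\nabla\varphi_Y\dd y.
\end{equation}
With $p=(v,r)\in\R^2\times\R$ we associate the rigid field $\xi_p(y):=v+ry^\perp$. The rigid fields orthogonal to the translations are the rotations about some point. We take this point as the origin of the $y$-plane, which moves $h^\eps$ by $O(\eps)$ only, and we choose the axes so that
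\[
\langle\xi_p,\xi_p\rangle=\mathcal Mp\cdot p,\qquad\mathcal M={\rm diag}(M_1,M_2,M_3),\qquad M_1\geq M_2 .
\]
We put $\mathcal M_\flat:={\rm diag}(M_1,M_2)$ and $\delta:=M_2^{-1}-M_1^{-1}\geq0$. The number $m_a:=M_1-m$ is the largest translational added mass. We call the body a \emph{balanced disc} if $\cS$ is a disc whose center is the center of mass. This is equivalent to $\cS$ being a disc centered at $y=0$.

The velocity of the body relative to $U$, its impulse and its oscillation energy are
\begin{equation}\label{unknowns}
\begin{gathered}
v^\eps:=R(\theta^\eps)^\top\big((h^\eps)'-U(t,h^\eps)\big),\qquad r^\eps:=\eps(\theta^\eps)',\\
k^\eps:=R(\theta^\eps)\mathcal M_\flat v^\eps,\qquad e^\eps:=\tfrac12M_3(r^\eps)^2+\tfrac12\delta\,(M_2v_2^\eps)^2 .
\end{gathered}
\end{equation}
By \eqref{data}, $(k^\eps,e^\eps)(0)$ has a limit $(k_0,e_0)$.

\begin{Definition}\label{def-slip}
For $k\in\R^2$ and $e>0$ with $2e\neq\delta|k|^2$ we set
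\[
\sigma(k,e):=\frac{\int\sin^2\vartheta\,(2e-\delta|k|^2\sin^2\vartheta)^{-1/2}\dd\vartheta}{\int(2e-\delta|k|^2\sin^2\vartheta)^{-1/2}\dd\vartheta},
\]
where we integrate over the $\vartheta\in\T$ such that $\delta|k|^2\sin^2\vartheta<2e$. We set $\sigma:=0$ if $e=0$, and $\sigma:=1$ if $2e=\delta|k|^2>0$. The mean slip velocity is
\[
\bar v(k,e):=\big(M_1^{-1}+\delta\,\sigma(k,e)\big)k .
\]
The separatrix is $\Sigma:=\{(k,e):2e=\delta|k|^2\}$ if $\delta>0$, and $\Sigma:=\emptyset$ if $\delta=0$.
\end{Definition}

Our main theorem describes the zero-radius limit on arbitrary time intervals.

\begin{theorem}\label{THEO}
There are a constant $c_*>0$ and a function $\mathfrak a:\R^2\times[0,\infty)\to[0,\infty)$, depending only on the body, with
\begin{equation}\label{avanish}
\mathfrak a(k,e)=0\quad\text{if }k=0,\text{ or if }e\leq c_*|k|^2,\text{ or if the body is a balanced disc,}
\end{equation}
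such that the following holds for every $T>0$. For small $\eps$ the functions $(h^\eps,k^\eps,e^\eps)$ are bounded in $W^{1,\infty}(0,T)$, and
\begin{equation}\label{fluidconv}
|u^\eps-U|(t,x)\leq C\eps+\frac{C\eps^2}{\eps^2+|x-h^\eps(t)|^2},\qquad t\in[0,T],\ x\in\cF^\eps(t).
\end{equation}
Every limit point $(h,k,e)$ in $C^0([0,T])$, as $\eps\to0$, starts from $(h_0,k_0,e_0)$ and satisfies almost everywhere
\begin{subequations}\label{LIM}
\begin{align}
h'&=U(t,h)+\bar v(k,e),\label{LIM1}\\
k'&=-DU(t,h)^\top k+(|\cS|-m)\,a(t,h)+\big(\gamma-mW(t,h)+\Gamma\big)\,\bar v(k,e)^\perp,\label{LIM2}\\
e'&=\delta\,\sigma(k,e)\,k\cdot k',\label{LIM3}
\end{align}
\end{subequations}
where $\Gamma$ is a measurable scalar function such that
\begin{equation}\label{Gammabound}
|\Gamma(t)|\leq\mathfrak a(k(t),e(t))\,\max_{0\leq t'\leq t}\big|W(t',h(t'))-W(t,h(t))\big| .
\end{equation}
\end{theorem}

The body oscillates like a pendulum on the time scale $\eps$. Outside $\Sigma$, Equation \eqref{LIM3} expresses the conservation of the action $\int_\T(2e-\delta|k|^2\sin^2\vartheta)_+^{1/2}\dd\vartheta$ of these oscillations. The function $\mathfrak a$, defined in \eqref{defa}, is the rescaled area of the fluid which is trapped around the oscillating body. This fluid keeps the vorticity of the place where it was caught, and $\Gamma$ is its excess of vorticity over the surrounding flow.

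When $\Gamma=0$, System \eqref{LIM} is a closed differential equation with locally Lipschitz coefficients outside $\Sigma$. This gives the convergence of the whole family.

\begin{corollary}\label{COR}
Let $(h,k,e)$ be a solution on $[0,T]$ of \eqref{LIM} with $\Gamma=0$, which starts from $(h_0,k_0,e_0)$ and does not meet $\Sigma$. Assume one of the following:
\begin{itemize}
\item[(a)] the body is a balanced disc;
\item[(b)] $e_0=0$, or $e<c_*|k|^2$ on $[0,T]$;
\item[(c)] $W$ is constant near the curve $\{(t,h(t)):0\leq t\leq T\}$.
\end{itemize}
Then $(h^\eps,k^\eps,e^\eps)\to(h,k,e)$ uniformly on $[0,T]$. If in addition $\delta=0$ or $e_0=0$, then $h^\eps\to h$ in $C^1([0,T])$ and
\begin{equation}\label{Taylor}
(m+m_a)h''=(|\cS|+m_a)\,a(t,h)+\big(\gamma+m_aW(t,h)\big)\big(h'-U(t,h)\big)^\perp .
\end{equation}
\end{corollary}

In particular \eqref{Taylor} holds for all times and all data for a balanced disc, and for all times when $\delta=r_0=0$. For every body other than a balanced disc, the memory term does occur for some data.

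\begin{theorem}\label{THEO-memory}
Assume that the body is not a balanced disc. There is $\eta>0$, depending only on the body, with the following property. If $|k_0|\leq\eta|r_0|$ and $k_0\cdot\nabla\omega_0(h_0)\neq0$, then for every limit point in Theorem~\ref{THEO} there are $c,t_0>0$ such that $\bar v(k,e)\neq0$ and $|\Gamma(t)|\geq ct$ for almost every $t\in(0,t_0)$.
\end{theorem}

Finally the size $\eps^2$ of the circulation is critical, since a slightly larger circulation makes the body follow the fluid.

\begin{prop}\label{PROP-large}
Replace $\gamma$ in \eqref{data} by $\gamma_\eps$, with $|\gamma_\eps|\to\infty$ and $\eps\gamma_\eps^2\leq1$. Then $h^\eps$ converges locally uniformly to the solution of $h'=U(t,h)$, $h(0)=h_0$.
\end{prop}

The zero-radius limit of \eqref{SYS} was first studied by Glass, Lacave and Sueur \cite{GLS} for a body of fixed mass. Light bodies, whose mass tends to zero, were treated by Glass, Munnier and Sueur \cite{GMS} in an irrotational fluid, by Glass, Lacave and Sueur \cite{GLS2} with vorticity, and by Glass and Sueur \cite{GS} for several bodies. These three works assume that the circulation around each light body is fixed and nonzero and that the vorticity vanishes near it. The Kutta--Joukowski force then dominates, and the limit is a point vortex whatever the shape. Sueur \cite[Introduction]{Sueur} singled out the case of a circulation vanishing with $\eps$ as one where the shape should matter. Theorem~\ref{THEO} confirms this, and allows the body to travel through the vorticity.

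Laws of the form \eqref{Taylor} go back to Taylor \cite{T17,T28}. Auton, Hunt and Prud'homme \cite{AHP} obtained the force on a small circular cylinder by neglecting the variation of the velocity gradient. Their lift coefficient is recovered when $W$ is constant and $\gamma=|\cS|W$. Equations for general shapes in non-uniform potential flows were derived by Galper and Miloh \cite{GM}. To our knowledge, no convergence theorem from \eqref{SYS} to \eqref{Taylor} or to \eqref{LIM} was available. That a free body can carry an ``atmosphere'' of irrotational fluid was observed by Roenby and Aref \cite{RA}.

Our starting point is the idea of Glass, Lacave, Munnier and Sueur \cite{GLMS}. If the Euler equations are tested against the gradients of the Kirchhoff potentials, both the pressure and the time derivative of the rotational part of the velocity disappear, and the coupling between this part and the solid velocity is gyroscopic. We apply this idea to the disturbance $u^\eps-U$, with a modulated velocity as in \cite{GMS,GLS2}. The excess vorticity $\omega^\eps-W$ need not be small near the body, but at leading order its force does no work, and this gives uniform bounds. We then average by means of invariant measures, in the spirit of Artstein and Vigodner \cite{AV} and Bornemann \cite{Bo}, treating the excess vorticity as one of the fast variables.

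Two points are left open. We do not determine $\Gamma$ when fluid is trapped, and we do not select among the solutions of \eqref{LIM} once they have reached $\Sigma$.

\bigskip

The paper is organized as follows. In Section~\ref{sec:decomp} we decompose $u^\eps-U$ in the frame of the body. Section~\ref{sec:explicit} states a normal form of Newton's equations and describes the fast dynamics. Theorem~\ref{THEO}, Corollary~\ref{COR} and Proposition~\ref{PROP-large} are deduced in Section~\ref{sec:main}. The normal form is computed in Section~\ref{sec:normal}, the trapped fluid is studied in Section~\ref{sec:trap}, and Section~\ref{sec:memory} contains the proof of Theorem~\ref{THEO-memory}.

\section{Decomposition of the disturbance velocity}\label{sec:decomp}

We fix $T>0$ and drop the index $\eps$ when no limit is taken. Up to Lemma~\ref{lem-bounds} included, we only assume $\eps\gamma^2\leq1$, and the constants depend neither on $\eps$ nor on $\gamma$. We write $R=R(\theta)$ and $p=(v,r)$, see \eqref{unknowns}.

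\medskip\noindent
{\it Kirchhoff potentials and stream functions.}
Since $X\cdot n$ has zero mean on $\partial\cS$, we have $|\nabla\varphi_X(y)|\leq C\|X\|_{C^1(\cS)}(1+|y|)^{-2}$. We set
\[
\Phi_p:=\varphi_{\xi_p},\qquad V_p:=\nabla\Phi_p-\xi_p .
\]
Let $\mathcal H$ be the space of harmonic functions in $\cF$ which are smooth up to the boundary and vanish at infinity. Such a function is $O(|y|^{-1})$, its gradient is $O(|y|^{-2})$, and it has a harmonic conjugate in $\mathcal H$. Let $\psi_p\in\mathcal H$ satisfy $\nabla^\perp\psi_p=\nabla\Phi_p$. The field $V_p$ is tangent to $\partial\cS$, so that $V_p=\nabla^\perp\Psi_p$ with $\Psi_p=0$ on $\partial\cS$. By linearity in $p$ there are $y_c\in\R^2$ and $c_1\in\R$ such that
\begin{equation}\label{Psi}
\Psi_p(y)=v^\perp\cdot(y-y_c)-r\big(\tfrac12|y|^2-c_1\big)+\psi_p(y).
\end{equation}

\medskip\noindent
{\it The frame of the body.}
With $x=h+\eps Ry$ we define the following functions of $(t,y)$:
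\begin{gather*}
w:=R^\top(u-U)(t,x),\qquad Z:=(\omega-W)(t,x),\qquad q:=(\pi-P)(t,x),\\
\mathsf U:=\eps^{-1}R^\top\big(U(t,x)-U(t,h)\big),\qquad\mathsf W:=W(t,x)=\curl\mathsf U,\qquad\mathsf a:=R^\top a(t,x),\\
X:=\xi_p-\eps\mathsf U,\qquad V:=w-X .
\end{gather*}
Thus $RX$ is the solid velocity minus $U$, and $RV$ is the fluid velocity minus the solid velocity. The field $V$ is divergence-free and tangent to $\partial\cS$, and fluid particles move according to $y'=V/\eps$. Since $\omega$ is transported by $u$ and $W$ by $U$,
\begin{equation}\label{transport}
\partial_tZ+\eps^{-1}V\cdot\nabla Z=-(Rw)\cdot\nabla W(t,x),\qquad Z|_{t=0}=0,\qquad|Z|\leq2\|\omega_0\|_{L^\infty}.
\end{equation}
Let $G=G(t,h,\theta):=R^\top DU(t,h)R$. From $\mathsf U=\int_0^1R^\top DU(t,h+\lambda\eps Ry)Ry\dd\lambda$ we get $|\mathsf U|\leq C|y|$ in $\R^2$, and
\begin{equation}\label{Uexp}
\mathsf U=Gy+O(\eps)\ \text{ in }C^1(\cS),\qquad\eps\partial_t\mathsf U=r(\partial_\theta G)y+O\big(\eps(1+|p|)\big)\ \text{ in }C^0(\cS).
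\end{equation}

\medskip\noindent
{\it The rotational part.}
We decompose
\begin{equation}\label{decomp}
w=\nabla\varphi_X+\eps b,\qquad\text{so that}\qquad V=V_p+\eps\big(\mathsf U-\nabla\varphi_{\mathsf U}+b\big).
\end{equation}
The field $b$ vanishes at infinity and satisfies
\[
\div b=0,\quad\curl b=Z\ \text{ in }\cF,\qquad b\cdot n=0\ \text{ on }\partial\cS,\qquad\int_{\partial\cS}b\cdot\tau\dd l=\tilde\gamma:=\gamma-\int_\cS\mathsf W\dd y .
\]
Its vorticity, including the sheet on the boundary, is the compactly supported measure
\[
{\rm d}\varrho:=Z\dd y|_{\cF}+(b\cdot\tau)\dd l|_{\partial\cS}.
\]
We let $\mathcal T$ be the conformal map from $\cF$ onto $\{|z|>1\}$ such that $\mathcal T(y)=y/c_0+O(1)$ at infinity, with $c_0>0$. It is smooth up to the boundary and bi-Lipschitz.

\begin{lemma}\label{lem-b}
We have
\begin{gather}
|b(y)|\leq C\int_\cF\frac{|Z(y')|}{|y-y'|}\dd y'+\frac{C|\tilde\gamma|}{1+|y|},\label{bpoint}\\
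\|b\|_{L^6}+\|b\|_{L^\infty}+\int\frac{{\rm d}|\varrho|}{1+|y|}\leq C\big(1+|\gamma|+\|Z\|_{L^{3/2}}\big).\label{bnorm}
\end{gather}
Moreover, for every $f\in\mathcal H$,
\begin{equation}\label{orth}
\int_\cF b\cdot\nabla f\dd y=0\qquad\text{and}\qquad\int f\dd\varrho=0 .
\end{equation}
\end{lemma}

\begin{proof}
With $z=\mathcal T(y)$ and $z'=\mathcal T(y')$, the method of images (see \cite{ILN}) gives
\[
(b_1-ib_2)(y)=\frac{\mathcal T'(y)}{2i\pi}\bigg[\frac{\tilde\gamma}z+\int_\cF\Big(\frac1{z-z'}-\frac1{z(z\overline{z'}-1)}\Big)Z(y')\dd y'\bigg].
\]
Since $|z\overline{z'}-1|\geq|z-z'|$, we obtain \eqref{bpoint}. The $L^6$ bound is then the Hardy--Littlewood--Sobolev inequality. The other two bounds in \eqref{bnorm} follow from $|Z|\leq C$ and $(1+|y|)^{-1}\in L^3$. As $b=O(|y|^{-1})$ at infinity, the first identity in \eqref{orth} is an integration by parts. Finally $\int f\dd\varrho=-\int_\cF b\cdot\nabla^\perp f\dd y$, and $\nabla^\perp f$ is the gradient of an element of $\mathcal H$.
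\end{proof}

\section{Explicit form of the dynamics of the small body}\label{sec:explicit}

\subsection{Normal form}
From now on $a$, $W$ and $DU$, when written without arguments, are evaluated at $(t,h(t))$. We put $K:=\mathcal M_\flat v=R^\top k$. For $p^*=(v^*,r^*)\in\R^3$ we define
\begin{align*}
\mathcal A(p,p^*)&:=\big\langle r\xi_{p^*}-r^*\xi_p,(\partial_\theta G)y\big\rangle+\big\langle Gy,r^*v^\perp-rv^{*\perp}\big\rangle,\\
\mathcal B(p,p^*)&:=-\int V_p^\perp\cdot\nabla\Phi_{p^*}\dd\varrho .
\end{align*}
The next statement is proved in Section~\ref{sec:normal}.

\begin{prop}\label{PROP-normal}
For all $t\in[0,T]$ and $p^*\in\R^3$,
\begin{multline}\label{NF}
\mathcal Mp'\cdot p^*+\frac1\eps K\cdot(r^*v^\perp-rv^{*\perp})=-K\cdot Gv^*+\int_\cS\big(R^\top a+W\xi_p^\perp\big)\cdot\xi_{p^*}\,({\rm d}y-{\rm d}m)\\
+\mathcal A(p,p^*)+\mathcal B(p,p^*)+\mathcal R\cdot p^*,
\end{multline}
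where $|\mathcal R|\leq C\eps\big(1+|\gamma|+|p|+\|Z\|_{L^{3/2}}\big)^2$.
\end{prop}

\subsection{Gyroscopic terms}
The form $\mathcal A$ is visibly skew-symmetric. The first part of the next lemma is the counterpart of the skew-symmetry found in \cite{GLMS}. The second part prepares the averaging.

\begin{lemma}\label{lem-B}
The form $\mathcal B$ is skew-symmetric. Let $\ell^*\in\R^2$ be a fixed unit vector and set
\begin{gather*}
v^*:=R^\top\ell^*,\qquad p^*:=(v^*,0),\qquad\Psi^*(\theta,y):=\Psi_{p^*}(y),\\
g_0:=(v+ry_c^\perp)^\perp\cdot v^*,\qquad g:=g_0-(r\partial_\theta+V_p\cdot\nabla)\Psi^* .
\end{gather*}
Then $g$ is linear in $p$, $|g|\leq C|p|(1+|y|)^{-1}$, and
\[
\mathcal B(p,p^*)=\tilde\gamma g_0+\int_\cF Zg\dd y .
\]
\end{lemma}

\begin{proof}
For any $p^*$ the function $\xi_p^\perp\cdot\nabla\Phi_{p^*}=(v^\perp-ry)\cdot\nabla\Phi_{p^*}$ belongs to $\mathcal H$. By \eqref{orth}, $\mathcal B(p,p^*)=-\int(\nabla\Phi_p)^\perp\cdot\nabla\Phi_{p^*}\dd\varrho$, which is skew-symmetric.

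For the particular $p^*$ of the statement we have $\partial_\theta v^{*\perp}=v^*$ and $V_p\cdot\nabla\psi_{p^*}=V_p^\perp\cdot\nabla\Phi_{p^*}$. Hence \eqref{Psi} gives
\[
g=-V_p^\perp\cdot\nabla\Phi_{p^*}-\big(r\partial_\theta\psi_{p^*}+v^{*\perp}\cdot\nabla\Phi_p\big).
\]
This implies the bound on $g$. The parenthesis belongs to $\mathcal H$, so that $\mathcal B(p,p^*)=\int g\dd\varrho$. On $\partial\cS$ we have $g=g_0$, because $\Psi^*$ vanishes there for all $\theta$ and $V_p$ is tangent.
\end{proof}

Let us set
\[
E:=\tfrac12\mathcal Mp\cdot p=e+\frac{|k|^2}{2M_1},\qquad F:=-DU^\top k+(|\cS|-m)a,\qquad d:=\int_\cS y\,({\rm d}y-{\rm d}m).
\]
If we take $p^*=p$ in \eqref{NF}, all the skew-symmetric terms disappear and we find
\begin{equation}\label{eqE}
E'=F\cdot Rv+r\partial_\theta(a\cdot Rd)+\mathcal R\cdot p .
\end{equation}
If we take $p^*$ as in Lemma~\ref{lem-B}, the left-hand side of \eqref{NF} is $k'\cdot\ell^*$. As $\partial_\theta v^*=-v^{*\perp}$, we have $\mathcal A(p,p^*)=r\partial_\theta\langle Gy,v^*\rangle$. Therefore
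\begin{multline}\label{eqk}
k'\cdot\ell^*=\big(F+(|\cS|-m)W(Rv)^\perp\big)\cdot\ell^*+r\partial_\theta\big(\langle Gy,v^*\rangle-Wd\cdot v^{*\perp}\big)\\
+\tilde\gamma g_0+\int_\cF Zg\dd y+\mathcal R\cdot p^* .
\end{multline}

\subsection{Fast dynamics}
We freeze $k\in\R^2$, so that $K=R(\theta)^\top k$ and $v=\mathcal M_\flat^{-1}K$ are functions of $\theta$. In the fast time $s=t/\eps$, the body and the nearby fluid particles obey at leading order
\begin{subequations}\label{fast}
\begin{gather}
\dot\theta=r,\qquad M_3\dot r=K^\perp\cdot v,\label{pendulum}\\
\dot y=V_p(y).\label{particle}
\end{gather}
\end{subequations}
This defines a complete smooth flow on $\T\times\R\times\overline\cF$, whose generator we denote by $\mathcal L_k$. With $\vartheta:=\theta-\arg k$ we have
\begin{equation}\label{components}
k\cdot Rv=|k|^2\big(M_1^{-1}+\delta\sin^2\vartheta\big),\qquad k^\perp\cdot Rv=K^\perp\cdot v=-\delta|k|^2\sin\vartheta\cos\vartheta .
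\end{equation}
Thus \eqref{pendulum} is the classical pendulum form of Kirchhoff's equations, see \cite[Chapter VI]{Lamb}. It preserves the compact sets
\[
\mathcal C_{k,e}:=\big\{(\theta,r):M_3r^2+\delta|k|^2\sin^2\vartheta=2e\big\}.
\]

\begin{lemma}\label{lem-average}
Let $\mu$ be a finite signed measure on $\mathcal C_{k,e}$ which is invariant under \eqref{pendulum}. Then $\int r\partial_\theta f\dd\mu=0$ for all $f\in C^1(\T)$, and $\int Rv\dd\mu=\mu(\mathcal C_{k,e})\,\bar v(k,e)$.
\end{lemma}

\begin{proof}
The functions $r\partial_\theta f$ and $k^\perp\cdot Rv=M_3\dot r$ are derivatives along the flow, so their integrals vanish. If $\delta|k|=0$, then $Rv=k/M_1=\bar v$. Otherwise, by \eqref{components}, we have to check that $\int\sin^2\vartheta\dd\mu=\mu(\mathcal C_{k,e})\sigma(k,e)$.

If $e=0$, then $\sin\vartheta=0$ on $\mathcal C_{k,e}$. If $2e=\delta|k|^2$, the set $\mathcal C_{k,e}$ consists of two saddles, where $\sin^2\vartheta=1$, and of heteroclinic orbits, which carry no finite invariant measure. In the other cases it consists of two periodic orbits. On each of them $\mu$ is a multiple of ${\rm d}s=|{\rm d}\vartheta/r|$, and the time average of $\sin^2\vartheta$ is $\sigma(k,e)$.
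\end{proof}

For $k\neq0$, let $\mathcal K_k(\theta,r)$ be the set of $y\in\cF$ such that the orbit of \eqref{fast} through $(\theta,r,y)$ is bounded on $\R$. We define
\begin{equation}\label{defa}
\mathfrak a(k,e):=\sup_{(\theta,r)\in\mathcal C_{k,e}}|\mathcal K_k(\theta,r)|\quad\text{if }k\neq0,\qquad\mathfrak a(0,e):=0 .
\end{equation}
The following result, proved in Section~\ref{sec:trap}, shows that $\mathfrak a$ is finite and satisfies \eqref{avanish}.

\begin{prop}\label{PROP-trap}
Let $k\neq0$ and consider the orbits of \eqref{fast} in $\mathcal C_{k,e}\times\cF$.
\begin{itemize}
\item[(i)] There is $L$, depending only on the body and on an upper bound for $e/|k|^2$, such that each orbit either stays in $\{|y|\leq L\}$ for all $s\in\R$ or tends to infinity in at least one time direction.
\item[(ii)] There is $c_*>0$, depending only on the body, such that no orbit is bounded if $e\leq c_*|k|^2$. For a balanced disc no orbit is bounded, whatever $e$.
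\end{itemize}
\end{prop}

\section{Proof of the main result}\label{sec:main}

We begin with the uniform bounds.

\begin{lemma}\label{lem-bounds}
For $\eps$ small and $\eps\gamma^2\leq1$ we have $|p|+\|Z\|_{L^{3/2}}\leq C$ on $[0,T]$.
\end{lemma}

\begin{proof}
Let $N:=(1+E)^{1/2}+\|Z\|_{L^{3/2}}$. The source term in \eqref{transport} is supported in a disc $B$ of radius $C/\eps$. By \eqref{bpoint} and the inequalities of H\"older and of Hardy--Littlewood--Sobolev,
\[
\eps\|b\|_{L^{3/2}(B\cap\cF)}\leq C\eps|B|^{1/2}\|Z\|_{L^{3/2}}+C\eps^{2/3}|\tilde\gamma|\leq CN .
\]
Moreover $\|\nabla\varphi_X\|_{L^{3/2}}\leq C(1+|p|)$. Since the flow of $V$ preserves the area, \eqref{transport} and \eqref{decomp} give $\|Z(t)\|_{L^{3/2}}\leq C\int_0^tN$. On the other hand \eqref{eqE} gives $|E'|\leq C|p|(N+\eps N^2)$. Hence
\[
N(t)\leq C+C\int_0^t(N+\eps N^2).
\]
As long as $\eps N\leq1$ we obtain $N\leq C\exp(2CT)$, and we conclude by continuity.
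\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP-large}]
By Lemma~\ref{lem-bounds} and \eqref{eqk},
\[
k'=\gamma_\eps\big(R(v+ry_c^\perp)\big)^\perp+O(1)=\gamma_\eps\big((h+\eps Ry_c)'-U(t,h)\big)^\perp+O(1).
\]
As $k$ is bounded, $h(t)=h_0+\int_0^tU(t',h(t'))\dd t'+O(\eps+|\gamma_\eps|^{-1})$. The result follows from Gronwall's lemma.
\end{proof}

From now on $\gamma$ is fixed. Then $\|b\|_{L^\infty}\leq C$, and \eqref{decomp} gives \eqref{fluidconv} as well as
\begin{equation}\label{VVp}
V=V_p+O(\eps)\quad\text{on bounded subsets of }\overline\cF .
\end{equation}
Moreover $\mathcal R=O(\eps)$ and $\tilde\gamma=\gamma-|\cS|W+O(\eps)$. By \eqref{eqE} and \eqref{eqk}, $(h,k,e)$ is bounded in $W^{1,\infty}(0,T)$. The choice $p^*=(0,1)$ in \eqref{NF} gives
\begin{equation}\label{eqr}
\eps\theta'=r,\qquad\eps M_3r'=K^\perp\cdot v+O(\eps).
\end{equation}
We also need to know which values $Z$ can take near the body.

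\begin{lemma}\label{lem-values}
For $t\in[0,T]$ and $y\in\cF$ with $|y|\leq\eps^{-1/2}$, there is $t'\in[0,t]$ such that
\[
Z(t,y)=W(t',h(t'))-W(t,h(t))+O(\sqrt\eps).
\]
\end{lemma}

\begin{proof}
Let $x(\cdot)$ be the trajectory of $u$ which passes through $h+\eps Ry$ at time $t$. Let $t'\leq t$ be the first time at which $|x-h|\leq\sqrt\eps$. On $[0,t')$ the derivative of $W(\cdot,x(\cdot))$ is $(u-U)\cdot\nabla W$, which is $O(\eps)$ by \eqref{fluidconv}. Thus
\[
\omega(t,x(t))=\omega_0(x(0))=W(t',x(t'))+O(\eps)=W(t',h(t'))+O(\sqrt\eps),
\]
while $W(t,x(t))=W(t,h(t))+O(\sqrt\eps)$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{THEO}]
We restore the index $\eps$ and consider a sequence along which $(h^\eps,k^\eps,e^\eps)\to(h,k,e)$ uniformly.

\smallskip\noindent{\it Step 1. Limit measures.}
After a further extraction there are probability measures $\nu_t$ on $\T\times\R$ such that, for every continuous $f$,
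\[
\int_0^Tf(t,\theta^\eps,r^\eps)\dd t\to\int_0^T\!\!\int f\dd\nu_t\dd t .
\]
By \eqref{unknowns}, $\nu_t$ is carried by $\mathcal C_{k(t),e(t)}$ for almost every $t$. If $f(t,\theta,r,y)$ is continuous with compact support, Lemma~\ref{lem-bounds} gives
\[
\limsup_{\eps\to0}\Big|\int_0^T\!\!\int_\cF Z^\eps f(t,\theta^\eps,r^\eps,y)\dd y\dd t\Big|\leq C\|f\|_{L^3({\rm d}y\,{\rm d}\nu_t\,{\rm d}t)} .
\]
After a last extraction, there is therefore $\bar Z=\bar Z_t(\theta,r,y)$ in $L^{3/2}({\rm d}y\,{\rm d}\nu_t\,{\rm d}t)$ such that
\begin{equation}\label{Zbar}
\int_0^T\!\!\int_\cF Z^\eps f(t,\theta^\eps,r^\eps,y)\dd y\dd t\to\int_0^T\!\!\iint\bar Z_tf\dd y\dd\nu_t\dd t .
\end{equation}
Since $(1+|y|)^{-1}\in L^3$, this extends to all continuous $f$ with $|f|\leq C(1+|y|)^{-1}$. By Lemma~\ref{lem-values}, almost everywhere,
\begin{equation}\label{range}
\min_{t'\leq t}W(t',h(t'))\leq\bar Z_t+W(t,h(t))\leq\max_{t'\leq t}W(t',h(t')).
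\end{equation}

\smallskip\noindent{\it Step 2. Invariance.}
For $f\in C_c^1(\T\times\R\times\overline\cF)$ we deduce from \eqref{transport}, \eqref{VVp} and \eqref{eqr} that
\[
\eps\frac{\rm d}{{\rm d}t}\int_\cF Z^\eps f(\theta^\eps,r^\eps,y)\dd y=\int_\cF Z^\eps(\mathcal L_{k^\eps}f)(\theta^\eps,r^\eps,y)\dd y+O(\eps).
\]
There is no boundary term because $V\cdot n=0$. The left-hand side tends to zero in the sense of distributions. Using a countable dense set of test functions, we obtain, for almost every $t$ and all $f$,
\begin{equation}\label{invariance}
\iint\bar Z_t\,\mathcal L_{k(t)}f\dd y\dd\nu_t=0 .
\end{equation}
The class of test functions is stable under the flow of \eqref{fast}, so the measure $\bar Z_t\,{\rm d}y\,{\rm d}\nu_t$ is invariant. In the same way \eqref{eqr} shows that $\nu_t$ is invariant under \eqref{pendulum}. As \eqref{particle} preserves the area, ${\rm d}y\,{\rm d}\nu_t$ is invariant under \eqref{fast}. Consequently the function $\bar Z_t$ is invariant, and $|\bar Z_t|^{3/2}{\rm d}y\,{\rm d}\nu_t$ is a finite invariant measure.

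\smallskip\noindent{\it Step 3. The mean force of the excess vorticity.}
Let $\zeta$ be an invariant function, integrable for ${\rm d}y\,{\rm d}\nu_t$ and with bounded support. It satisfies \eqref{invariance} with $f=\Psi^*$, and its marginal $(\int\zeta\dd y)\,\nu_t$ is invariant under \eqref{pendulum}. We have
\begin{equation}\label{g0}
g=g_0-\mathcal L_k\Psi^*,\qquad g_0=(Rv)^\perp\cdot\ell^*-r\partial_\theta(y_c\cdot v^{*\perp}).
\end{equation}
Hence Lemma~\ref{lem-average} gives
\begin{equation}\label{meanforce}
\iint\zeta g\dd y\dd\nu_t=\Big(\iint\zeta\dd y\dd\nu_t\Big)\,\bar v(k,e)^\perp\cdot\ell^* .
\end{equation}

Assume first that $k(t)\neq0$. By Poincar\'e's recurrence theorem, the orbits which tend to infinity in some time direction are negligible for $|\bar Z_t|^{3/2}{\rm d}y\,{\rm d}\nu_t$. By Proposition~\ref{PROP-trap}(i), $\bar Z_t$ vanishes almost everywhere outside the bounded set $\{y\in\mathcal K_{k(t)}(\theta,r)\}$. We may thus take $\zeta=\bar Z_t$ in \eqref{meanforce}, and we define
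\begin{equation}\label{defGamma}
\Gamma(t):=\iint\bar Z_t\dd y\dd\nu_t .
\end{equation}
The bound \eqref{Gammabound} follows from \eqref{range} and \eqref{defa}.

If $k(t)=0$, then $v=\bar v=0$ and $V_p=r\nabla^\perp\Psi_{(0,1)}$. Hence $\Psi_{(0,1)}$ is a first integral, and it tends to $-\infty$ at infinity by \eqref{Psi}. We apply \eqref{meanforce} to $\zeta=\bar Z_t\mathbf 1_{\{|\Psi_{(0,1)}|\leq j\}}$ and let $j\to\infty$, which is licit since $g\in L^3$. We set $\Gamma(t):=0$ in this case. In both cases we have proved that
\begin{equation}\label{meanforce2}
\iint\bar Z_tg\dd y\dd\nu_t=\Gamma(t)\,\bar v(k,e)^\perp\cdot\ell^* .
\end{equation}

\smallskip\noindent{\it Step 4. The limit system.}
We pass to the limit in the sense of distributions in $(h^\eps)'=U(t,h^\eps)+R(\theta^\eps)v^\eps$, in \eqref{eqk} and in \eqref{eqE}. By Lemma~\ref{lem-average}, $Rv$ is replaced by $\bar v$ and the terms of the form $r\partial_\theta f$ disappear. The first equation gives \eqref{LIM1}. With \eqref{Zbar}, \eqref{g0} and \eqref{meanforce2}, the second one gives
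\[
k'=F+\big((|\cS|-m)W+\gamma-|\cS|W+\Gamma\big)\bar v^\perp,
\]
which is \eqref{LIM2}. The third one gives $E'=F\cdot\bar v=k'\cdot\bar v$. Since $e=E-|k|^2/(2M_1)$, this is \eqref{LIM3}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR}]
If $\delta=0$, then $\sigma$ does not appear in \eqref{LIM}. Let $\delta>0$. On $\{2e>\delta|k|^2\}$ the function $\sigma$ is smooth. If $\lambda:=2e/(\delta|k|^2)<1$, the substitution $\sin\vartheta=\sqrt\lambda\sin\alpha$ gives
\[
\sigma=\lambda\,\frac{\int_0^{\pi/2}\sin^2\alpha\,(1-\lambda\sin^2\alpha)^{-1/2}\dd\alpha}{\int_0^{\pi/2}(1-\lambda\sin^2\alpha)^{-1/2}\dd\alpha},
\]
which is smooth for $\lambda\in[0,1)$. Thus \eqref{LIM} with $\Gamma=0$ has locally unique solutions outside $\Sigma$, and it preserves there the condition $e=0$.

Let $(\hat h,\hat k,\hat e)$ be a limit point, with memory term $\hat\Gamma$. Let $[0,t_1]$ be the largest interval on which it coincides with $(h,k,e)$, and suppose that $t_1<T$. We claim that $\hat\Gamma=0$ slightly beyond $t_1$. By \eqref{avanish}, \eqref{Gammabound} and continuity, this holds in Cases (a) and (c), and when $e<c_*|k|^2$. If $e_0=0$ and $\delta=0$, then $\hat e\equiv0$ by \eqref{LIM3}, and \eqref{avanish} applies. If $e_0=0$ and $\delta>0$, then $e\equiv0$, and $k\neq0$ because $\Sigma$ is avoided, so that $e<c_*|k|^2$. The claim and local uniqueness contradict the definition of $t_1$. The limit point is therefore unique.

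By \eqref{unknowns}, $|R(\theta^\eps)v^\eps-k^\eps/M_1|^2\leq2\delta e^\eps$. If $\delta=0$ or $e_0=0$, it follows that $(h^\eps)'$ converges uniformly and that $k=M_1\bar v$, with $\bar v=h'-U(t,h)$. We obtain \eqref{Taylor} by inserting $\bar v'=h''-a-DU\,\bar v$ and $(DU-DU^\top)\bar v=W\bar v^\perp$ in \eqref{LIM2}.
\end{proof}

\section{Computation of the normal form}\label{sec:normal}

We now prove Proposition~\ref{PROP-normal}. We fix $p^*$ with $|p^*|\leq1$ and write $\xi,\xi^*,\Phi,\Phi^*$ for $\xi_p,\xi_{p^*},\Phi_p,\Phi_{p^*}$. The two terms of \eqref{scal} are denoted by $\langle\cdot,\cdot\rangle_g$ and $\langle\cdot,\cdot\rangle_a$, in this order. We use the bracket $[X,Y]:=(X\cdot\nabla)Y-(Y\cdot\nabla)X$. For divergence-free fields it equals $-\nabla^\perp(Y^\perp\cdot X)$.

\begin{lemma}\label{lem-bracket}
We have
\[
\int_{\partial\cS}\Big(\frac12|\nabla\varphi_X|^2-X\cdot\nabla\varphi_X\Big)\xi^*\cdot n\dd l=\langle X,[X,\xi^*]\rangle_a .
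\]
\end{lemma}

\begin{proof}
Since $\xi^*$ is rigid, the field $(\xi^*\cdot\nabla\varphi_X)\nabla\varphi_X-\frac12|\nabla\varphi_X|^2\xi^*$ is divergence-free in $\cF$. It is $O(|y|^{-3})$, so its flux through $\partial\cS$ vanishes. The left-hand side is therefore equal to
\[
\int_{\partial\cS}\big((X\cdot n)\xi^*-(\xi^*\cdot n)X\big)\cdot\nabla\varphi_X\dd l=\int_{\partial\cS}(\xi^{*\perp}\cdot X)\,\partial_\tau\varphi_X\dd l .
\]
We integrate by parts on $\partial\cS$ and use $\partial_\tau f=n\cdot\nabla^\perp f$. This gives $\int_{\partial\cS}\varphi_X[X,\xi^*]\cdot n\dd l$, which is the right-hand side by Green's formula.
\end{proof}

The pressure can now be eliminated exactly.

\begin{lemma}\label{lem-exact}
We have
\begin{multline}\label{exact}
\frac{\rm d}{{\rm d}t}\langle X,\xi^*\rangle+\frac1\eps\langle X,[X,\xi^*]\rangle=\int_\cS\mathsf a\cdot\xi^*({\rm d}y-{\rm d}m)-\int_\cS\mathsf WX^\perp\cdot\xi^*\dd m\\
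-\int_\cF\mathsf Ww^\perp\cdot\nabla\Phi^*\dd y-\int V^\perp\cdot\nabla\Phi^*\dd\varrho+\frac\eps2\int_{\partial\cS}|b|^2\,\xi^*\cdot n\dd l .
\end{multline}
\end{lemma}

\begin{proof}
Let $\tilde u:=u-U$ and $u_\cS:=h'+\theta'(x-h)^\perp$. The difference of the two Euler equations is
\[
\partial_t\tilde u+\nabla\big(\pi-P+\tfrac12|\tilde u|^2+U\cdot\tilde u\big)+W(t,x)\tilde u^\perp+(\curl\tilde u)u^\perp=0 .
\]
By the chain rule,
\[
R\,\partial_tw=\partial_t\tilde u+(u_\cS\cdot\nabla)\tilde u-\theta'\tilde u^\perp=\partial_t\tilde u+\nabla(u_\cS\cdot\tilde u)+(\curl\tilde u)u_\cS^\perp .
\]
Hence, in the variable $y$,
\[
\partial_tw+\eps^{-1}\nabla\big(q+\tfrac12|w|^2-X\cdot w\big)+\mathsf Ww^\perp+ZV^\perp=0\quad\text{in }\cF .
\]
We multiply by $\nabla\Phi^*$ and integrate over $\cF$. For fixed $\eps$, the field $w$ is divergence-free and curl-free for large $|y|$, so that $w$ and $\partial_tw$ are $O(|y|^{-1})$. The function under the gradient is then $O(\log|y|)$, and there is no contribution from infinity.

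By \eqref{orth}, $\int_\cF w\cdot\nabla\Phi^*\dd y=\langle X,\xi^*\rangle_a$. On $\partial\cS$ we have
\begin{gather*}
\tfrac12|w|^2-X\cdot w=\tfrac12|\nabla\varphi_X|^2-X\cdot\nabla\varphi_X+\eps V\cdot b-\tfrac12\eps^2|b|^2,\\
(V\cdot b)\,\xi^*\cdot n=(b\cdot\tau)\,V^\perp\cdot\nabla\Phi^*,
\end{gather*}
the second identity because $V$ and $b$ are tangent. With Lemma~\ref{lem-bracket} we arrive at
\begin{multline}\label{fluidpart}
\frac{\rm d}{{\rm d}t}\langle X,\xi^*\rangle_a+\frac1\eps\langle X,[X,\xi^*]\rangle_a=-\frac1\eps\int_{\partial\cS}q\,\xi^*\cdot n\dd l-\int_\cF\mathsf Ww^\perp\cdot\nabla\Phi^*\dd y\\
-\int V^\perp\cdot\nabla\Phi^*\dd\varrho+\frac\eps2\int_{\partial\cS}|b|^2\,\xi^*\cdot n\dd l .
\end{multline}

The material point $x=h+\eps Ry$ of the body has velocity $U(t,x)+RX$. Its acceleration is thus $R\big(\mathsf a+(X\cdot\nabla)\mathsf U+\partial_tX+\eps^{-1}rX^\perp\big)$. Newton's laws \eqref{Newton1}--\eqref{Newton2}, tested with the rigid field $R\xi^*$, read
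\[
\int_\cS\Big(\mathsf a+(X\cdot\nabla)\mathsf U+\partial_tX+\frac r\eps X^\perp\Big)\cdot\xi^*\dd m=\frac1\eps\int_{\partial\cS}q\,\xi^*\cdot n\dd l+\int_\cS\mathsf a\cdot\xi^*\dd y ,
\]
where the last term is the contribution of $P$. Since
\begin{gather*}
X\cdot[X,\xi^*]=rX^\perp\cdot\xi^*+\eps X\cdot(\xi^*\cdot\nabla)\mathsf U,\\
\xi^*\cdot(X\cdot\nabla)\mathsf U-X\cdot(\xi^*\cdot\nabla)\mathsf U=\mathsf WX^\perp\cdot\xi^*,
\end{gather*}
the left-hand side equals
\[
\frac{\rm d}{{\rm d}t}\langle X,\xi^*\rangle_g+\frac1\eps\langle X,[X,\xi^*]\rangle_g+\int_\cS(\mathsf a+\mathsf WX^\perp)\cdot\xi^*\dd m .
\]
Adding \eqref{fluidpart} gives \eqref{exact}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP-normal}]
We write $\simeq$ for equality up to a term bounded by $C\eps(1+|\gamma|+|p|+\|Z\|_{L^{3/2}})^2$. We have
\[
[\xi,\xi^*]=r^*v^\perp-rv^{*\perp},\qquad[\xi^*,Gy]=Gv^*+r^*(\partial_\theta G)y,
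\]
and $\langle\xi,\ell\rangle=K\cdot\ell$ for every constant field $\ell$. By \eqref{Uexp}, the left-hand side of \eqref{exact} is
\begin{multline*}
\simeq\mathcal Mp'\cdot p^*-r\langle(\partial_\theta G)y,\xi^*\rangle+\frac1\eps\langle\xi,[\xi,\xi^*]\rangle-\langle Gy,[\xi,\xi^*]\rangle+\langle\xi,[\xi^*,Gy]\rangle\\
=\mathcal Mp'\cdot p^*+\frac1\eps K\cdot(r^*v^\perp-rv^{*\perp})+K\cdot Gv^*-\mathcal A(p,p^*).
\end{multline*}
In the first two terms of the right-hand side of \eqref{exact} we may replace $\mathsf a$, $\mathsf W$ and $X$ by $R^\top a$, $W$ and $\xi$. For the third one we use $w-\nabla\Phi=\eps(b-\nabla\varphi_{\mathsf U})$, the $L^6$ bound in \eqref{bnorm}, $\nabla\Phi^*\in L^{6/5}$ and $|\mathsf W-W|\leq C\eps|y|$. We find
\[
-\int_\cF\mathsf Ww^\perp\cdot\nabla\Phi^*\dd y\simeq-W\int_\cF(\nabla\Phi)^\perp\cdot\nabla\Phi^*\dd y=W\int_\cS\xi^\perp\cdot\xi^*\dd y .
\]
To justify the last equality, extend $\nabla\Phi$ and $\nabla\Phi^*$ by $\xi$ and $\xi^*$ in $\cS$. Both extensions are divergence-free and belong to $L^2(\R^2)$. The first one, rotated by $\pi/2$, is curl-free, hence orthogonal to the second one.

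By \eqref{decomp}, $|V-V_p|\leq C\eps(1+|y|+\|b\|_{L^\infty})$. It then follows from \eqref{bnorm} that the fourth term is $\simeq\mathcal B(p,p^*)$ and that the last one is $\simeq0$. All the errors are linear in $p^*$, which proves \eqref{NF}.
\end{proof}

\section{Proof of Proposition~\ref{PROP-trap}}\label{sec:trap}

After a change of the unit of time we may assume that $|k|=1$. Then $M_1^{-1}\leq|v|\leq M_2^{-1}$ and $M_3r^2\leq2e$.

\medskip\noindent{\it Proof of (i).}
The vector $Y:=R(\theta)y$ satisfies $\dot Y=-Rv+R\nabla\Phi_p(y)$. Thus $|\dot Y|\leq C_1$. By \eqref{components} and the decay of $\nabla\Phi_p$, there is $L_0$ such that
\[
k\cdot\dot Y\leq-\frac1{2M_1}\qquad\text{whenever }|Y|\geq L_0 .
\]
The constants $C_1$ and $L_0$ depend only on the body and on an upper bound for $e$. An excursion out of the disc $\{|Y|\leq L_0\}$ which begins and ends on its boundary lasts at most $4M_1L_0$. It therefore stays in the disc of radius $L:=L_0+4C_1M_1L_0$. Consequently, if $|Y(s_0)|>L$, then $|Y|>L_0$ for all $s\geq s_0$ or for all $s\leq s_0$. In this time direction $|k\cdot Y|\to\infty$.

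\medskip\noindent{\it Proof of (ii).}
We assume $e\leq1$, which fixes $L$, and we suppose that there is a bounded orbit. By (i) it lies in $\{|y|\leq L\}$. We write $\mathcal T(y)=\exp(\rho+i\alpha)$, so that $\rho>0$ in $\cF$, and we set $\beta:=\alpha-\arg v$. Then
\[
\Psi_p=2c_0|v|\sinh\rho\,\sin\beta+r\Psi_{(0,1)},
\]
since the difference of the two sides is harmonic, bounded, and zero on $\partial\cS$. Equation \eqref{particle} becomes $\dot\rho=-J\partial_\alpha\Psi_p$, $\dot\alpha=J\partial_\rho\Psi_p$, with $J:=|\mathcal T'/\mathcal T|^2$. On $\{|y|\leq L\}$ the function $J$ lies between two positive constants, and $|\partial_\alpha\Psi_{(0,1)}|\leq C\rho$ because $\Psi_{(0,1)}$ vanishes for $\rho=0$. The derivative of $\arg v$ is $O(|r|)$. Therefore
\[
\frac{\rm d}{{\rm d}s}\log\rho=-2c_0J|v|\frac{\sinh\rho}\rho\cos\beta+O(\sqrt e),\qquad\frac{\rm d}{{\rm d}s}\cos\beta=-2c_0J|v|\cosh\rho\,\sin^2\beta+O(\sqrt e).
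\]
If $e\leq c_*$ with $c_*$ small, there is $c>0$ such that, along the orbit,
\begin{gather*}
\frac{\rm d}{{\rm d}s}\cos\beta\leq-c\ \text{ if }|\cos\beta|\leq\tfrac12,\\
\frac{\rm d}{{\rm d}s}\log\rho\geq c\ \text{ if }\cos\beta\leq-\tfrac12,\qquad\frac{\rm d}{{\rm d}s}\log\rho\leq-c\ \text{ if }\cos\beta\geq\tfrac12 .
\end{gather*}
If $\cos\beta(0)\leq\frac12$, then $\cos\beta\leq-\frac12$ for all large $s$, and $\rho\to\infty$ as $s\to+\infty$. Otherwise $\cos\beta>\frac12$ for all $s\leq0$, and $\rho\to\infty$ as $s\to-\infty$. Both cases contradict the boundedness of the orbit.

For a balanced disc we have $\Phi_{(0,1)}=0$ and $\delta=0$. By rotation invariance $\dot Y=V_{(k/M_1,0)}(Y)$. This equation does not depend on $e$, so the conclusion for $e=0$ holds for every $e$.\qed

\section{Proof of Theorem~\ref{THEO-memory}}\label{sec:memory}

We use the invariant curve theorem of Moser \cite{Moser} and R\"ussmann \cite{Russ} in the form below. The smooth dependence on parameters comes from Herman's proof by means of Hamilton's inverse function theorem, see \cite{Bost}.

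\begin{theorem}\label{KAM}
Let $I$ be an open interval. For $\kappa$ near $0$ in $\R^2$, let $f_\kappa:\T\times I\to\T\times\R$ be embeddings, jointly $C^\infty$ in $\kappa$ and in the point, such that every graph over $\T$ meets its image. Assume that $f_0(\alpha,j)=(\alpha+2\pi\varpi(j),j)$, and that for some $j_*\in I$ the number $\varpi(j_*)$ is Diophantine and $\varpi'(j_*)\neq0$. Then for small $\kappa$ the map $f_\kappa$ has an invariant graph $\{j=j_\kappa(\alpha)\}$, where $j_\kappa(\alpha)$ is $C^\infty$ in $(\kappa,\alpha)$ and equals $j_*$ for $\kappa=0$.
\end{theorem}

When $|k|^2/e$ is small, $r$ does not vanish on $\mathcal C_{k,e}$, and we may use $\theta$ as time in \eqref{particle}. With $\kappa:={\rm sign}(r)\,k/\sqrt e$ we obtain
\begin{equation}\label{thetatime}
\frac{{\rm d}y}{{\rm d}\theta}=V_{(v/r,1)}(y),\qquad\frac vr=\frac{\sqrt{M_3}\;\mathcal M_\flat^{-1}R(\theta)^\top\kappa}{\big(2-\delta\,(R(\theta)^\top\kappa)_2^2\big)^{1/2}} .
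\end{equation}
This equation is $2\pi$-periodic in $\theta$ and smooth in $\kappa$ near $0$.

\begin{lemma}\label{lem-atmosphere}
Assume that the body is not a balanced disc. For small $\kappa$ there are non-empty domains $\mathcal D(\theta,\kappa)\subset\cF$ which are transported by \eqref{thetatime}. They are bounded by $\partial\cS$ and by a Jordan curve which depends smoothly on $\theta\in\T$ and on $\kappa$.
\end{lemma}

\begin{proof}
Let $f_\kappa$ be the period map of \eqref{thetatime}. It is an area-preserving diffeomorphism of $\overline\cF$, so that every Jordan curve surrounding $\cS$ meets its image. For $\kappa=0$ the equation is autonomous, and by \eqref{Psi} its orbits lie on the curves $\{\frac12|y|^2-\psi=c\}$, where $\psi:=\psi_{(0,1)}$. For large $c$ these are Jordan curves. If $A(c)$ is the area they enclose, the period of the motion is $A'(c)$, by the coarea formula.

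Since $\cS$ is not a disc centered at $0$, the function $\psi\in\mathcal H$ is not zero. In terms of $j=\frac12|y|^2$ and of the polar angle $\alpha$, it has zero mean in $\alpha$, and
\[
\psi=c_2\,j^{-N/2}\cos(N\alpha+\alpha_0)+O(j^{-(N+1)/2})
\]
for some integer $N\geq1$ and some $c_2\neq0$. This expansion can be differentiated. The curve $\{j-\psi=c\}$ is thus given by $j=c+(\psi+\psi\,\partial_j\psi)(c,\alpha)+O(c^{-3N/2-2})$, whence
\[
A(c)=\int_0^{2\pi}j\dd\alpha=2\pi c-\frac{N\pi}2c_2^2\,c^{-N-1}\big(1+o(1)\big).
\]
In particular $A$ is not affine on any half-line. Up to its sign, the rotation number of $f_0$ on the curve of level $c$ is $2\pi/A'(c)$. It has a nonzero derivative on some interval, on which it takes a Diophantine value. Theorem~\ref{KAM}, applied in action-angle coordinates, gives a smooth family of curves invariant under $f_\kappa$. We transport them by \eqref{thetatime}.
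\end{proof}

We turn to the proof of the theorem. The assumptions imply that $k_0\neq0$ and $r_0\neq0$. We treat the case $k_0\cdot\nabla\omega_0(h_0)<0$; in the other case the signs are reversed. Consider a limit point $(h,k,e)$ and the objects constructed in Section~\ref{sec:main}. For small times $\bar v\neq0$, so that $\Gamma$ is determined by \eqref{LIM2} and coincides with \eqref{defGamma}.

By \eqref{LIM1} we have $\frac{\rm d}{{\rm d}t}W(t,h(t))=\bar v\cdot\nabla W$, and $\bar v$ is the product of $k$ by a factor at least $M_1^{-1}$. Hence there are $c,t_0>0$ such that this derivative is at most $-c$ on $[0,t_0]$. With \eqref{range} we get, on this interval,
\begin{equation}\label{sign}
\omega_0(h_0)-W(t,h(t))\geq ct\qquad\text{and}\qquad\bar Z_t\geq0 .
\end{equation}

Recall that $2e_0\geq M_3r_0^2$. If $\eta$, $t_0$ and $\eps$ are small, then on $[0,t_0]$ the function $r^\eps$ keeps its sign, and $\kappa^\eps:={\rm sign}(r_0)k^\eps/\sqrt{e^\eps}$ is small and uniformly Lipschitz. We set $\mathcal D^\eps(t):=\mathcal D(\theta^\eps(t),\kappa^\eps(t))$. These domains lie in a fixed disc and their areas are at least some $A_0>0$.

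By Lemma~\ref{lem-atmosphere}, the normal velocity of the outer boundary of $\mathcal D^\eps(t)$ is the normal component of $\eps^{-1}V_p$, up to a term $O(|(\kappa^\eps)'|)=O(1)$. By \eqref{VVp} it differs by $O(1)$ from the normal component of $\eps^{-1}V$. The function $f^\eps:=Z^\eps+\mathsf W-\omega_0(h_0)$ is transported by $\eps^{-1}V$, and Lemma~\ref{lem-values} gives $|f^\eps|\leq C(t+\sqrt\eps)$ on $\overline{\mathcal D^\eps(t)}$. There is no flux through $\partial\cS$, so Reynolds' transport theorem yields
\[
\Big|\frac{\rm d}{{\rm d}t}\int_{\mathcal D^\eps(t)}f^\eps\dd y\Big|\leq C(t+\sqrt\eps),\qquad\text{hence}\qquad\Big|\int_{\mathcal D^\eps(t)}f^\eps\dd y\Big|\leq C(t^2+\sqrt\eps).
\]
Together with \eqref{sign} this gives, uniformly on $[0,t_0]$,
\[
\int_{\mathcal D^\eps(t)}Z^\eps\dd y\geq cA_0t-Ct^2-o(1).
\]
Let $\chi\in C_c(\R^2;[0,1])$ be equal to $1$ on all the domains $\mathcal D^\eps(t)$. As $W(t,h(t))$ is decreasing, Lemma~\ref{lem-values} shows that $Z^\eps\geq-o(1)$ on the support of $\chi$. The same lower bound therefore holds for $\int_\cF\chi Z^\eps\dd y$. We pass to the limit by \eqref{Zbar} and use $\bar Z_t\geq0$. For almost every $t\in(0,t_0)$ we find
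\[
\Gamma(t)\geq\iint\chi\bar Z_t\dd y\dd\nu_t\geq cA_0t-Ct^2 .
\]
After reducing $t_0$, this proves Theorem~\ref{THEO-memory}.\qed

\end{document}
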